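\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zt}{\mathbb{Z}/2}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\iip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Persistent $\Zt$-harmonic spinors]{$\Zt$-harmonic spinors in dimension 3 that survive all small perturbations outside a ball}
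\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nondegenerate $\Zt$-harmonic spinors branched along a smooth link in a closed 3-manifold occur in codimension one. We show that this picture breaks down for general branch sets. We construct a smooth metric $g_0$ on a closed 3-manifold, and a ball $U$, such that every metric which is $C^1$-close to $g_0$ and equal to it on $U$ carries uncountably many $\Zt$-harmonic spinors. Each is branched along infinitely many circles converging to a point. For the Dirac operator twisted by an $SU(2)$-connection the same holds on every closed oriented 3-manifold. Thus generic non-existence and generic regularity both fail for perturbations supported away from the branch set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main theorems, background and motivation}
Let $M$ be a closed, connected, oriented 3-manifold with a spin structure.

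\begin{definition}
A \emph{parameter} is a pair $p=(g,A)$ of a smooth metric and a smooth $SU(2)$-connection on $M\times\mathbb{C}^2$. The real part $\mathcal{S}$ of $\mathcal{S}_g\otimes\mathbb{C}^2$ is a Clifford bundle of real rank four, with Dirac operator $D_p$. In the \emph{untwisted case} $A$ is the trivial connection, so that $\mathcal S$ is the spinor bundle $\mathcal{S}_g$ and $D_p$ is the spin Dirac operator of $g$.
\end{definition}

\begin{definition}
A \emph{$\Zt$-harmonic spinor} for $p$ consists of a closed nowhere dense set $\Sigma$, called the branch set, a Euclidean line bundle $\mathcal{I}$ on $M\setminus\Sigma$ that extends across no point of $\Sigma$, and a nonzero section $\psi$ of $\mathcal{S}\otimes\mathcal{I}$ such that
\begin{itemize}
\item $D_p\psi=0$ on $M\setminus\Sigma$ and $\nabla\psi\in L^2$;
\item $|\psi|$ extends to a $C^{0,1/2}$ function on $M$ that vanishes on $\Sigma$.
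\end{itemize}
It is \emph{nondegenerate} along a smooth component of $\Sigma$ if $|\psi|\geq c\,\mathrm{dist}(\cdot,\Sigma)^{1/2}$ near that component, for some $c>0$.
\end{definition}

\begin{definition}
A $\Zt$-harmonic spinor is of \emph{chain type} if its branch set consists of a point $o$ and infinitely many disjoint smooth circles converging to $o$, and it is nondegenerate along each circle.
\end{definition}

\begin{theorem}\label{A}
Let $M$ be the product of $S^1$ and a closed oriented surface of sufficiently large genus. There are a spin structure, a smooth metric $g_0$, a ball $U\subset M$ and $\delta>0$ with the following property. Every smooth metric $g$ with
\[
g=g_0\ \text{ on }U,\qquad \|g-g_0\|_{C^1}<\delta
\]
carries continuum many untwisted $\Zt$-harmonic spinors of chain type. Their branch sets lie in $U$ and are pairwise different.
\end{theorem}

\begin{theorem}\label{B}
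Let $M$ be any closed, connected, oriented 3-manifold and let $U\subset M$ be a ball. There are a parameter $p_0=(g_0,A_0)$ and $\delta>0$ such that the same conclusion holds for every parameter $p=(g,A)$ with
\[
p=p_0\ \text{ on }U,\qquad \|g-g_0\|_{C^1}+\|A-A_0\|_{C^0}<\delta .
\]
\end{theorem}

Taubes \cite{T1,T2} introduced $\Zt$-harmonic spinors to describe the failure of compactness in gauge theory. The twisted ones above are the limits that appear for the Seiberg--Witten equation with two spinors \cite{HW}. Takahashi \cite{Tak} asked how the pairs $(\Sigma,\psi)$ can be parametrized, and gave a finite dimensional local model near a nondegenerate spinor branched along a smooth curve. His theory was developed further by Parker \cite{Pa} and by He, Parker and Walpuski \cite{HPW}. They showed that the nondegenerate spinors with smooth branch set form a manifold whose projection to the space of parameters is Fredholm of index $-1$. Such spinors therefore appear along walls of codimension one.

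Two expectations have guided the subject; see \cite[Section 1.1]{Tak}, \cite[Remark 1.2]{Pa} and \cite{DW}. The first is that the wall picture holds for all $\Zt$-harmonic spinors, so that a generic perturbation removes them. The second is that for generic parameters the branch set is a smooth curve. In general the branch set is known to be rectifiable \cite{Zh}, and smooth near points of frequency $\frac12$ \cite{LPZ}. What happens to the deformation theory for singular branch sets is raised in \cite[Remark 1.4]{HPW}.

The neighborhoods of a metric used in \cite[(1.3)]{Tak} consist of the $C^2$-small perturbations supported at a fixed positive distance from the branch set. Theorem \ref{A} exhibits a neighborhood of this kind in which \emph{every} metric has a $\Zt$-harmonic spinor whose branch set is not even a finite graph. So both expectations are false in that setting. Likewise, every finite dimensional family through $p_0$ that is constant on $U$ consists, near $p_0$, entirely of parameters with $\Zt$-harmonic spinors.

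This behavior has no counterpart in the known cases. Ordinary harmonic spinors in dimension 3 can be removed by changing the metric in any open set \cite{ADH}. The wall of a nondegenerate spinor $\psi$ has conormal $\dot p\mapsto\ip{\dot D\psi}{\psi}$, which by unique continuation is nonzero on variations of $A$ supported in any open set.

The closest earlier examples are due to Chen and He \cite{CH}. They construct a smooth metric on $\R^3$ and a $\Zt$-harmonic 1-form whose branch set has a Cantor set of singular points, by inserting shrinking ellipses at zeros; see also \cite{Y2}. There the metric is fitted to one solution. The difficulty here is that one metric on $U$ has to work for all perturbations outside $U$.

\begin{remark}
We do not settle the two conjectures for perturbations that are allowed everywhere on $M$. The metric $g_0$ is very special inside $U$, and we do not claim that the parameters with $\Zt$-harmonic spinors have an interior point in the $C^\infty$ topology. The theorems show that a proof of either conjecture has to perturb near the unknown branch set, and has to use that freedom in an essential way.
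\end{remark}

\subsection{Outline of the proof and structure of the paper}
We start from an ordinary harmonic spinor that equals $z^N$ on a Euclidean ball, so that it vanishes along the $t$-axis. A perturbation outside the ball has two effects. It creates a small disturbance near the origin, and it creates an obstruction $\Lambda\in\R$ to solving the Dirac equation.

The metric $g_0$ contains infinitely many \emph{sites} on the axis, arranged in levels that converge to the origin. At a site the spinor can either stay unbranched or branch along a tiny circle. In the second case we say that the site is \emph{on}. Turning a site on changes $\Lambda$ by a definite small amount, and emits a field like that of a point source. Level by level, we choose which sites to turn on so that $\Lambda$ becomes smaller and the disturbance is cancelled on a smaller ball. The cancellation is needed because the sites of the next level are much more fragile. In the limit $\Lambda=0$.

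Section 2 collects preliminaries. Section 3 constructs the branched local solutions. Section 4 gives two changes of the metric. One creates a site. The other, the \emph{mixer}, lets sources on the axis cancel an arbitrary disturbance. Section 5 defines $g_0$, and Section 6 carries out the iteration. Two computations are in the Appendix.

Some of the ideas come from elsewhere. Obtaining a robust phenomenon from a Cantor set of choices is the principle of the blenders of Bonatti and D\'iaz \cite{BD}. Cancelling a field by point sources is known as active cloaking \cite{GMO}. Our model circle is one of the examples of Donaldson \cite{Do} and Yan \cite{Y1}. The use of divergence-free frames follows \cite{Sa,Lin}, and Lemma \ref{inv} is an instance of Gromov's algebraic solution of underdetermined equations \cite{Gr}.

\section{Basic setting and results}

\subsection{The Euclidean Dirac operator}
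We identify $\R^3$ with $\operatorname{Im}\HH$ and write $x=\qi t+\qj z$ with $t\in\R$ and $z\in\mathbb{C}=\R+\R\qi$. The line $z=0$ is the \emph{axis}. Balls are denoted by $B(y,r)$ and $B_r=B(0,r)$. Spinors are $\HH$-valued functions and
\[
D=\qi\,\partial_t+2\qj\,\partial_{\bar z},
\]
with all coefficients acting on the left. Then $D$ commutes with right multiplication by $\HH$, and $Dz^N=0$. A fundamental solution is $G(x)=-x/4\pi|x|^3$. Convolution with $G$ is symmetric for the real $L^2$ product $\ip{\cdot}{\cdot}$. The same brackets denote the pointwise product when no confusion can arise.

A harmonic spinor $u$ on a spherical shell splits uniquely as $u=u^++u^-$. The \emph{incoming part} $u^+$ extends harmonically to the inside. The \emph{outgoing part} $u^-$ extends harmonically to the outside and decays at infinity.

We say that a tensor is $O_\ell(a)$ if its $j$-th derivatives are bounded by $C_j\,a\,\ell^{-j}$ for all $j\geq0$.

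\subsection{Deformations of nondegenerate spinors}
We use the following form of the deformation theory. See \cite{BW} and \cite{HPW} for part \textbf{a}, and \cite[Corollary 1.6]{Pa} and \cite[Theorem 1.6]{HPW} for part \textbf{b}.

\begin{theorem}\label{def}
Let $\Phi_0$ be a $\Zt$-harmonic spinor for $(g,A_0)$ on a closed 3-manifold, nondegenerate along a smooth link $\Sigma$. Let $\cD$ be the closed extension of the Dirac operator in $L^2(\mathcal S\otimes\mathcal I)$ that allows the singularities of order $-\frac12$ of the derivatives $\nabla_\eta\Phi_0$, where $\eta$ is a normal vector field along $\Sigma$.

\noindent\textbf{a.} $\cD$ is self-adjoint and Fredholm.

\noindent\textbf{b.} Suppose $\ker\cD=\R\Phi_0$. Then $\Phi_0$ extends to a smooth family of nondegenerate solutions $(\Sigma_A,\Phi_A)$ of $D_{g,A}\Phi_A=\lambda(A)\Phi_A$, for $A$ near $A_0$. The first derivatives of $\Phi_A$ with respect to $A$ lie in the domain of the operator $\cD$ attached to $\Phi_A$.
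\end{theorem}

In particular $\Sigma_A$ varies smoothly, $\Phi_A$ varies smoothly away from $\Sigma$, and the norms $\|\nabla\Phi_A\|_{L^2}$ and $\||\Phi_A|\|_{C^{0,1/2}}$ are locally bounded.

Changing $A$ adds to the Dirac operator an arbitrary field $V$ of traceless symmetric endomorphisms of $\mathcal S$. Where $\varphi\neq0$, the equation $V\varphi=v$ has a solution $V$ that depends smoothly on $(\varphi,v)$ and linearly on $v$. So any spinor can be made harmonic away from its zeros by changing $A$.

\begin{lemma}\label{simple}
Consider a self-adjoint Fredholm realization of a Dirac operator, and a nowhere zero solution $\varphi$ on a ball $O$ away from the branch set. There is an arbitrarily small change of $A$, supported in $O$ and keeping $\varphi$ harmonic, after which every element of the kernel is a real multiple of $\varphi$ on $O$.
\end{lemma}

\begin{proof}
Among the small $V$ with compact support in $O$ and $V\varphi=0$, choose one that minimizes the dimension of the kernel. By first order perturbation theory, every $u$ in that kernel satisfies $\ip{V'u}{u}=0$ for all such $V'$. Pointwise, $V'$ is an arbitrary traceless symmetric endomorphism of $\varphi^\perp$. Hence $u=f\varphi$ on $O$ for a real function $f$. The Dirac equation gives $df\cdot\varphi=0$.
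\end{proof}

\subsection{Backgrounds}
Put $\F=\HH$ in the untwisted case and $\F=\R$ in the twisted case.

\begin{definition}
A \emph{background of order $N$} is a parameter $p_*$ that is Euclidean, with trivial connection, on a ball $B_1\subset M$, together with a spinor $\psi_*$ such that $\ker D_{p_*}=\psi_*\F$ and $\psi_*=z^N$ on $B_1$.
\end{definition}

\begin{lemma}\label{back}
Let $N\geq3$. There is an untwisted background of order $N$ on the product of $S^1$ and a surface of genus $N+1$. There is a twisted one on every $M$, with $B_1$ inside any given ball.
\end{lemma}

\begin{proof}
By \cite{Bu} there is a Riemann surface $C$ of genus $N+1$ with a point $o$ such that $\mathcal{O}(2No)$ is the canonical bundle and $h^0(\mathcal{O}(No))=1$. In a suitable coordinate at $o$, the section of the spin structure $\mathcal{O}(No)$ is $z^N\sqrt{dz}$. Choose a conformal metric that equals $|dz|^2$ on a large enough disc, and take the product with a long circle carrying the periodic spin structure. Since $D^2=-\partial_t^2+D_C^2$, the kernel consists of the harmonic spinors of $C$. It has real dimension four.

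In the twisted case choose a solid torus in $M$ with a flat product metric, containing $B_1$. Choose $A$ flat on it, so that $\mathcal S$ has trivial holonomy there. Extend $z^N$ to a section $\psi_*$ with no zeros off the core; this is possible because $\mathcal S$ has rank four. Change $A$ outside the solid torus to make $\psi_*$ harmonic. Then apply Lemma \ref{simple} and unique continuation.
\end{proof}

\section{Branched circles with prescribed incoming field}

The next proposition describes what happens at a site. Seen from outside, a branched circle looks like a smooth source $F(h)$ that depends on the incoming field $h$.

\begin{pro}\label{switch}
For every sufficiently large $N$ there are a finite set $\mathcal{A}$ and constants $c_1,C>0$, and for each $\alpha\in\mathcal A$ a harmonic polynomial
\[
P_\alpha=z^N+(\text{terms of degree less than }N),
\]
with the following properties. To each harmonic spinor $h$ on $B_8$ with $\|h-P_\alpha\|_\infty\leq c_1$ there is assigned $F_\alpha(h)\in C_c^\infty(B_3;\HH)$ such that:

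\noindent\textbf{a.} There is a $\Zt$-harmonic spinor $\psi$ on $B_8$, nondegenerate along a smooth circle in $B_1$, that equals $h+G*F_\alpha(h)$ on $B_8\setminus B_3$. On $B_5$, both $\|\nabla\psi\|_{L^2}$ and $\||\psi|\|_{C^{0,1/2}}$ are at most $C$.

\noindent\textbf{b.} We have $\|F_\alpha(h)-F_\alpha(h')\|_\infty\leq C\|h-h'\|_\infty$ and
\[
|\ip{F_\alpha(h)}{h'}-\ip{F_\alpha(h')}{h}|\leq C\|h-h'\|_\infty^2 .
\]
\noindent\textbf{c.} The vectors $(m_\alpha,\sigma_\alpha)=\big(\int F_\alpha(P_\alpha),\,\ip{F_\alpha(P_\alpha)}{P_\alpha}\big)$ span $\HH\oplus\R$ with nonnegative coefficients.
\end{pro}

\begin{proof}
\textbf{Step 1: a closed model.} Lemma \ref{model} gives a $\Zt$-harmonic spinor $\Phi_0$ on $\R^3$, nondegenerate along a circle in $B_1$ and nowhere zero outside $B_1$. Outside $B_1$ write $\Phi_0=h_0+e_0$ for its incoming and outgoing parts. Then $e_0=Gm_0+O(|x|^{-3})$ with $m_0\neq0$.

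Embed the Euclidean ball $B_9$ in $S^3$. Extend $\Phi_0$ from $B_9$ without new zeros, and choose the connection outside $B_9$ so that $\Phi_0$ is harmonic. Call the resulting Dirac operator $D$ again. By Lemma \ref{simple} and unique continuation we may assume $\ker\cD=\R\Phi_0$. Applying the lemma once more, we may also assume that $D$ is invertible on single-valued spinors. Indeed, a single-valued solution cannot agree with the branched $\Phi_0$ on a ball.

Let $\mathcal{H}^+$ and $\mathcal{H}^-$ be the Hilbert spaces of $L^2$ harmonic spinors on $B_8$ and on $\{|x|>2\}\subset\R^3$. Let $\chi$ equal $1$ on $B_6$ and be supported in $B_7$. For $(h,e)\in\mathcal H^+\times\mathcal H^-$ near $(h_0,e_0)$ put
\[
\Psi=\Phi_0+\chi\,(h-h_0+e-e_0)\quad\text{on }S^3\setminus B_2 .
\]
Choose a smooth traceless symmetric $V=V(h,e)$, supported in $6\leq|x|\leq7$ and vanishing at $(h_0,e_0)$, with $(D+V)\Psi=0$. It depends smoothly on $(h,e)$. Fix a traceless symmetric $V_*$ supported outside $B_9$ with $\ip{V_*\Phi_0}{\Phi_0}\neq0$. This number is the derivative of $\lambda$ in the direction $V_*$. So Theorem \ref{def} and the implicit function theorem give smooth $\tau(h,e)\in\R$ and $\Phi(h,e)$ with
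\[
(D+V+\tau V_*)\Phi=0 .
\]
For $c$ near $1$ define
\[
\Theta(h,e,c)=\big(e-c\,\Phi(h,e)^-,\ \tau(h,e)\big)\in\mathcal H^-\times\R,
\]
where the outgoing part is taken on $1<|x|<5$.

If $\Theta=0$, then $\Psi-c\Phi$ has no outgoing part. It therefore extends across $B_2$ to a single-valued solution of $D+V$, and so it vanishes. Thus each zero of $\Theta$ gives a $\Zt$-harmonic spinor on the Euclidean ball $B_8$ that equals $h+e$ outside $B_2$.

\textbf{Step 2: $\Theta^{-1}(0)$ is a manifold.} Since $\Phi^-$ is harmonic on $\{|x|>1\}$, its derivative is a compact operator into $\mathcal H^-$. Hence $\partial_{(e,c)}\Theta$ is Fredholm of index $0$.

We show that $d\Theta$ is onto at $(h_0,e_0,1)$. It suffices to show that its range is dense. Let $e_1\in\mathcal H^-$ be harmonic on $\{|x|>1\}$ and let $\tau_1\in\R$. Since $D$ is invertible, there is $y$ on $S^3\setminus B_2$ with $Dy=\tau_1V_*\Phi_0$ and $y^-=e_1$. Vary $(h,e)$ in the direction $(y^+,e_1)$. Then $\dot\Psi=\chi y$. So $u=\dot\Psi-y$ extends by zero across $B_2$, and
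\[
\cD u=-\dot V\Phi_0-\tau_1V_*\Phi_0,\qquad \cD\dot\Phi=-\dot V\Phi_0-\dot\tau V_*\Phi_0 .
\]
Pairing with $\Phi_0$ gives $\dot\tau=\tau_1$. Hence $\dot\Phi=u-\dot c\,\Phi_0$ for some $\dot c\in\R$. As $u^-=0$, we get $d\Theta(y^+,e_1,\dot c)=(e_1,\tau_1)$.

So near the base point $\mathcal{L}=\Theta^{-1}(0)$ is a Hilbert manifold, and the projection $\pi:\mathcal L\to\mathcal H^+$ is Fredholm of index $0$. Since $c$ is determined by $(h,e)$, we regard $\mathcal L$ as a submanifold of $\mathcal H^+\times\mathcal H^-$.

\textbf{Step 3: $\pi$ is a local diffeomorphism somewhere.} Fix $\chi_0$ that vanishes near $\overline{B_2}$ and equals $1$ on a neighborhood of $\{|x|\geq3\}$. Put
\[
F(e)=D(\chi_0e),\qquad [e,h]=\ip{F(e)}{h}.
\]
Then $G*F(e)=\chi_0e$. If $[e,h]=0$ for all harmonic polynomials $h$, then $e=0$ by the multipole expansion.

The boundary term on $\partial B_4$ in Green's formula for $h+e$ and $h'+e'$ is $[e,h']-[e',h]$. Along a curve in $\mathcal L$, the spinor and its derivative are harmonic in $B_4$, and there is no boundary term at the circle by Theorem \ref{def}. Hence
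\begin{equation}\label{liou}
[e,\dot h]=[\dot e,h]\quad\text{along every curve in }\mathcal L .
\end{equation}
Taking the exterior derivative gives $[\dot e,\dot h']=[\dot e',\dot h]$ for any two tangent vectors at a point of $\mathcal L$.

Choose a point where $\kappa=\dim\ker d\pi$ is minimal, and suppose $\kappa>0$. Near this point $\pi$ has constant rank. Its image is a submanifold $\mathcal N$ of codimension $\kappa$, and its fibres have dimension $\kappa$. Every tangent space of the fibre over $h$ lies in
\[
\{u\in\mathcal H^-:\ [u,\dot h]=0\text{ for all }\dot h\in T_h\mathcal N\}.
\]
This space has dimension at most $\kappa$ and depends only on $h$. So the fibre contains a straight segment. We obtain $\Zt$-harmonic spinors $\psi_s$, $0\leq s\leq1$, with branch circles $\Sigma_s$ and
\[
\psi_s=h+e+su\quad\text{outside }B_2,\qquad u\neq0 .
\]

The relation $\psi_s=(1-s)\psi_0+s\psi_1$ continues analytically along every path that avoids $\Sigma_0\cup\Sigma_s\cup\Sigma_1$. A small loop around a point of $\Sigma_s\setminus(\Sigma_0\cup\Sigma_1)$ would change the sign of the left side only. Hence $\Sigma_s\subset\Sigma_0\cup\Sigma_1$ for all $s$. The $\Sigma_s$ are graphs over a fixed circle and vary continuously, so they all coincide.

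Now $\psi_1-\psi_0$ extends by $u$ to a two-valued harmonic spinor on $\R^3\setminus\Sigma_0$. Its norm is continuous and vanishes on $\Sigma_0$, so it is subharmonic on $\R^3$. It also tends to $0$ at infinity. Thus $u=0$, a contradiction.

\textbf{Step 4: conclusion.} On an open set of $\mathcal H^+$ we now have a smooth map $h\mapsto e(h)$ with graph in $\mathcal L$. Put $F(h)=F(e(h))$. Properties \textbf{a} and \textbf{b} hold near each point of this set; the second inequality in \textbf{b} follows from \eqref{liou} and Taylor's formula.

The vector $m(h)=\int F(h)$ is close to $m_0$, so it is nonzero. By \eqref{liou} the function $\sigma(h)=\ip{F(h)}{h}$ has derivative $2\ip{m(h)}{\dot h}$ in a constant direction $\dot h$. Since harmonic polynomials are dense in $\mathcal H^+$, we can choose a polynomial $P$ with $m(P)\neq0$ and $\sigma(P)\neq0$.

Right multiplication by a unit quaternion $q$ gives a new family, with $(m,\sigma)$ replaced by $(mq,\sigma)$. The substitution $x\mapsto-x$ replaces $(m,\sigma)$ by $(-m,-\sigma)$. Taking $q\in\{\pm1,\pm\qi,\pm\qj,\pm\qk\}$, we get sixteen families whose vectors span $\HH\oplus\R$ with nonnegative coefficients. This is an open condition. For $N>\deg P$, add $\epsilon z^N$ to each of the sixteen polynomials, with $\epsilon>0$ small. Then divide all spinors by $\epsilon$.
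\end{proof}

From now on $N\geq3$ is fixed as in Proposition \ref{switch}. For a point $y$ on the axis, a type $\alpha$ and a size $r$, put
\[
P_y(x)=r^NP_\alpha\Big(\frac{x-y}{r}\Big),\qquad
F_y(h)(x)=r^{N-1}F_\alpha\big(r^{-N}h(y+r\,\cdot)\big)\Big(\frac{x-y}{r}\Big).
\]
Thus $F_y(h)$ is supported in $B(y,3r)$. It is defined for harmonic $h$ on $B(y,8r)$ with $\|h-P_y\|_\infty\leq c_1r^N$, and
\begin{gather}
\|F_y(h)\|_\infty\leq Cr^{N-1},\qquad \|F_y(h)-F_y(h')\|_\infty\leq Cr^{-1}\|h-h'\|_\infty,\label{F1}\\
|\ip{F_y(h)}{h'}-\ip{F_y(h')}{h}|\leq Cr^2\|h-h'\|_\infty^2,\label{F2}\\
\textstyle\int F_y(P_y)=r^{N+2}m_\alpha,\qquad \ip{F_y(P_y)}{P_y}=r^{2N+2}\sigma_\alpha .\label{F3}
\end{gather}

\section{Perturbation of the metric}

\subsection{Frames}
Put $(I_1,I_2,I_3)=(\qj,\qk,\qi)$. A spinor $\psi$ defines three vector fields $X_a(\psi)=\psi I_a\bar\psi$. They form a positive orthogonal frame where $\psi\neq0$.

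Conversely, let $X=(X_1,X_2,X_3)$ be any positive frame. Let $g_X$ be the metric with the Euclidean volume form in which the $X_a$ are orthogonal and have a common length $f^2$. Put
\[
H(X)=\sum_{(a,b,c)\text{ cyclic}}(X_b\times X_c)\cdot\curl(X_b\times X_c).
\]
In the trivialization of the spinor bundle given by the frame, the usual formula for the Dirac operator reads
\begin{equation}\label{frame}
f\,D_{g_X}(fq)=\sum_aI_a\Big(X_aq+\tfrac12(\dv X_a)\,q\Big)+c_0\frac{H(X)}{\det X}\,q ,
\end{equation}
where $c_0\neq0$ is a universal real constant; compare \cite{Sa,Lin}.

Suppose that $\psi$ has no zeros on an open set, and that $X$ is close to $X(\psi)$ and equal to it outside a compact subset. The bundle map $\mathcal U(\psi q)=fq$ is $\HH$-linear and conformal. It is the identity where $X=X(\psi)$. We write
\[
\mathcal U^*D_{g_X}\,\mathcal U=D+\cP
\]
and call $\cP$ a \emph{modification}. It is a symmetric, $\HH$-linear, first order operator with compact support. The map $\mathcal U$ takes solutions of $D+\cP$ to harmonic spinors of $g_X$. By \eqref{frame}, $(D+\cP)\psi$ is small as soon as $\dv X_a$ and $H(X)$ are.

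Let $H'$ be the linearization of $H$ at $X(z^N)$. The next lemma is proved in the Appendix.

\begin{lemma}\label{inv}
On $\{z\neq0\}$ there is a linear differential operator $\mathcal{R}$, with smooth coefficients independent of $t$, such that $H'(\curl\mathcal Rf)=f$ for all functions $f$.
\end{lemma}

\begin{lemma}\label{newton}
On a region where $|z|$ is bounded above and below, let $X=X(z^N)+O_1(\tau)$ with $\tau$ small. Suppose $H(X)=H_0+H_1$, where $H_0=O_1(\tau')$ has compact support and $\tau'\leq\tau$. For every integer $s$ there is a divergence-free $Y=O_1(\tau')$, supported in $\operatorname{supp}H_0$, such that $H(X+Y)=H_1+O_1(\tau^s\tau')$.
\end{lemma}

\begin{proof}
Adding $-\curl\mathcal RH_0$ to $X$ replaces $H_0$ by a term that is $O_1(\tau\tau')$ and has no larger support. Repeat this $s$ times.
\end{proof}

\subsection{Sites}

\begin{pro}\label{site}
Fix $s\in\mathbb N$ and a type $\alpha$. Let $\rho$ be small, $b\leq1$, $d=\rho b$ and $r\leq\rho d^N$. Let $y=(t_y,0)$ and $T=\{|t-t_y|\leq b,\ |z|\leq2d\}$. There are a spinor $w_y$ supported in $T$ and a modification $\cP_y$ supported in $T\cap\{|z|>d\}$ such that:

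\noindent\textbf{a.} $w_y=O_d(r)$, and $z^N+w_y=P_y$ on $B(y,d)$.

\noindent\textbf{b.} The metric and the map $\mathcal U$ differ from the Euclidean ones by $O_d(rd^{-N})$.

\noindent\textbf{c.} $(D+\cP_y)(z^N+w_y)=O_d(\rho^s)$.

\noindent The constants do not depend on $\rho$, $b$, $r$ or $y$.
\end{pro}

\begin{proof}
The harmonic polynomial $Q=P_y-z^N$ is $O_b(rb^{N-1})$ on $B(y,2b)$. Let $\chi_1(t)=O_b(1)$ equal $1$ for $|t-t_y|\leq b/2$ and be supported in $|t-t_y|<b$. Let $\mathcal{J}$ be a right inverse of $2\qj\partial_{\bar z}$ on polynomials in $z,\bar z$ that raises the degree by one. Put
\[
v_1=-\mathcal J(\qi\chi_1'Q),\qquad v_{j+1}=-\mathcal J(\qi\partial_tv_j),\qquad \tilde w=\chi_1Q+v_1+\dots+v_s .
\]
Then $D\tilde w=\qi\partial_tv_s$ vanishes to order $s$ on the axis. So on $T$ we have $\tilde w=O_d(r)$ and $D\tilde w=O_d(r\rho^s)$. Also $\tilde w=Q$ for $|t-t_y|\leq b/2$.

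Now rescale lengths by $d$ and divide spinors by $d^N$. Put $\tau=rd^{-N}\leq\rho$. Let $\chi(|z|)$ equal $1$ for $|z|\leq\frac54$ and $0$ for $|z|\geq\frac74$. Put $w_y=\chi\tilde w$ and $\psi=z^N+w_y$.

Identify vector fields with 2-forms, and let $\eta=X(z^N+\tilde w)-X(z^N)$. Then $\eta=O_1(\tau)$. The divergences of the $X_a(\varphi)$ are bilinear in $\varphi$ and $D\varphi$, so $d\eta=O_1(\tau\rho^s)$. Let $\mathsf K$ be the homotopy operator of the radial contraction onto the axis, so that $\eta=d\mathsf K\eta+\mathsf Kd\eta$. Define
\[
X=X(z^N)+\chi\eta+d\chi\wedge\mathsf K\eta .
\]
Then $dX=\chi\,d\eta+d\chi\wedge\mathsf Kd\eta=O_1(\tau\rho^s)$. Moreover $X=X(\psi)$ for $|z|\leq\frac54$, for $|z|\geq\frac74$, and off the support of $\chi_1$.

On $1<|z|<2$ we have $H(X)=O_1(\tau)$. On $1<|z|\leq\frac54$ we have $H(X)=O_1(\tau\rho^s)$, by \eqref{frame}. Lemma \ref{newton} therefore corrects $X$, on a compact subset of $T\cap\{1<|z|<2\}$, so that $H(X)=O_1(\tau\rho^s)$. The divergence is unchanged. The modification defined by $X$ and $\psi$ has the stated properties.
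\end{proof}

\subsection{Mixers}
A point source on the axis emits only the lowest angular modes. To cancel a general disturbance we scatter its field at a modification that leaves $z^N$ almost harmonic.

On $\{z\neq0\}$ we use the local coordinates $(\zeta_1,\zeta_2,t)$ given by $\zeta_1-\qi\zeta_2=z^{2N+1}/(2N+1)$. As vector densities with respect to $d\zeta_1d\zeta_2dt$,
\begin{equation}\label{coord}
X(z^N)=(\partial_1,\ \partial_2,\ \beta\partial_t),\qquad \beta=|z|^{-2N}.
\end{equation}
Let $Y_a$ have components $(Y_{a1},Y_{a2},Y_{a3})$. Expanding the three terms of $H$ shows that, up to a positive factor,
\begin{equation}\label{Hprime}
H'(Y)=\partial_2Y_{13}-\partial_1Y_{23}+\beta^2\Big(\partial_t(Y_{21}-Y_{12})+\partial_1\frac{Y_{32}}{\beta}-\partial_2\frac{Y_{31}}{\beta}\Big).
\end{equation}
Fix a small ball $\Omega$ with closure in $\{1<|x|<2,\ z\neq0\}$. For $\gamma\in C_c^\infty(\Omega)$ put
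\[
Y_1=(\partial_2^2\gamma,\,-\partial_1\partial_2\gamma,\,0),\qquad Y_2=(-\partial_1\partial_2\gamma,\,\partial_1^2\gamma,\,0),\qquad Y_3=0 .
\]
Then $\dv Y_a=0$ and $H'(Y)=0$. Let $W_\gamma$ be the symmetric operator defined by
\[
\ip{W_\gamma(z^Nq')}{z^Nq}=\int\sum_a\ip{I_aY_aq'}{q}\,d\zeta_1d\zeta_2dt .
\]
It annihilates $z^N\HH$. Apply Lemma \ref{newton} to $X(z^N)+\mu Y$ with $\tau'=\mu^2$. For every $s$ and all small $\mu$ we obtain a modification supported in $\Omega$ with
\begin{equation}\label{mix}
\cP^{\mathrm{mix}}=\mu W_\gamma+O_1(\mu^2),\qquad (D+\cP^{\mathrm{mix}})z^N=O_1(\mu^s).
\end{equation}
Its metric and bundle map differ from the Euclidean ones by $O_1(\mu)$.

\begin{pro}\label{cloak}
For every $L\geq N$ there are $W=W_\gamma$, points $y_1,\dots,y_\ell$ of the segment $\{1<t<2,\ z=0\}$ and $C>0$ with the following property. For every harmonic polynomial $u$ of degree at most $L$ there are $m_1,\dots,m_\ell\in\HH$ with $|m_l|\leq C\|u\|$ such that
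\[
v=\sum_lG(\cdot-y_l)\,m_l\qquad\text{and}\qquad v'=-G*(Wv)
\]
satisfy
\begin{align*}
|v|+|u+v'|&\leq C\|u\|\,|x|^{L+1}&&\text{for }|x|\leq\tfrac12,\\
|v|+|v'|&\leq C\|u\|\,|x|^{-L}&&\text{for }|x|\geq3 .
\end{align*}
\end{pro}

\begin{proof}
\textbf{Step 1: reduction.} Let $\mathcal{Q}$ be the finite dimensional space spanned by the harmonic polynomials of degree at most $L$ and by the spinors $(\partial^jG)\,m$ with $|j|\leq L$ and $m\in\HH$. Suppose a distribution $f$ is supported in $1\leq|x|\leq2$ and is orthogonal to $\mathcal Q$. Taylor expansion of $G$ shows that $G*f$ is $O(|x|^{L+1})$ at the origin and $O(|x|^{-L})$ at infinity.

Let $\mathcal V$ be the space of finite sums $\sum G(\cdot-y)m_y$ with poles on the segment. Let $\mathcal V'$ be the subspace, of finite codimension, on which $Dv\perp\mathcal Q$. Define
\[
b_\gamma:\mathcal Q\to(\mathcal V')^*,\qquad b_\gamma(\varphi)(v)=\ip{W_\gamma v}{\varphi}.
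\]
We will find $\gamma$ with $\ker b_\gamma=z^N\HH$.

This suffices. Let $\chi$ equal $1$ on $B_1$ and be supported in $B_2$. The functional $\ip{D(\chi u)}{\cdot}$ on $\mathcal Q$ vanishes on $z^N\HH$. So there is $v\in\mathcal V'$, depending linearly on $u$, such that $f=Wv-D(\chi u)$ is orthogonal to $\mathcal Q$. Since $G*f=-v'-\chi u$, the estimates follow. Only finitely many poles occur, because $u$ ranges over a finite dimensional space.

Choose $\gamma$ so that $b_\gamma$ has maximal rank, and let $\varphi=z^Nq\in\ker b_\gamma$. For every $\gamma'$ the functional $b_{\gamma'}(\varphi)$ lies in the image of $b_\gamma$, since otherwise $b_{\gamma+\epsilon\gamma'}$ would have larger rank. Hence there is a subspace $\mathcal V''\subset\mathcal V$ of finite codimension with $\ip{W_{\gamma'}v}{\varphi}=0$ for all $v\in\mathcal V''$ and all $\gamma'$. Write $v=z^Nq'$. Integrating by parts twice, we find that
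\[
\mathcal C(q',q)=\partial_2\{I_1q',q\}-\partial_1\{I_2q',q\},\qquad\text{where }\{a,q\}=\ip{\partial_1a}{\partial_2q}-\ip{\partial_2a}{\partial_1q},
\]
vanishes on $\Omega$. By analyticity it vanishes on $\{z\neq0\}$.

\textbf{Step 2: $q$ is constant.} Fix $z\neq0$ and continue to complex values of $t$. We write $\sqrt{-1}$ for the new complex unit and extend $\ip{\cdot}{\cdot}$ bilinearly. The function $q$ is holomorphic for $\operatorname{Re}t>0$. For a pole $y\in(1,2)$, the spinor $G(\cdot-y)m$ has the factor $\big((t-y)^2+|z|^2\big)^{-3/2}$, which is singular at $t=y+\sqrt{-1}\,|z|$.

The strongest singularity of $\mathcal C$ at this point arises when both derivatives of $q'$ fall on that factor. Its coefficient is a nonzero multiple of the value at $t=y+\sqrt{-1}\,|z|$ of
\begin{equation}\label{coef}
\big\langle(\zeta_2I_1-\zeta_1I_2)\,z^{-N}\big(\sqrt{-1}\,|z|\,\qi+\qj z\big)m,\ \partial_\theta q(t,z)\big\rangle .
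\end{equation}
Here $\partial_\theta=\zeta_1\partial_2-\zeta_2\partial_1$ generates the rotations about the axis.

Suppose that for infinitely many $y$ this coefficient were nonzero for some $m=m_y$ and some $z$. A nontrivial combination of the corresponding spinors $G(\cdot-y)m_y$ would lie in $\mathcal V''$. Singularities at different points cannot cancel, so $\mathcal C$ would not vanish.

Hence the coefficient is zero for all $m$ and $z$, and for all but finitely many $y$. So the holomorphic function \eqref{coef} of $t$ vanishes identically. For real $t$, its imaginary part shows that $\partial_\theta q=0$.

By \eqref{frame} and \eqref{coord}, the equation $D\varphi=0$ now reads
\[
\frac{\zeta_1I_1+\zeta_2I_2}{|\zeta|}\,\partial_{|\zeta|}q+\beta I_3\,\partial_tq=0 .
\]
Only the first factor depends on the angle. So both derivatives of $q$ vanish, and $\varphi\in z^N\HH$.
\end{proof}

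\section{Proof of the main theorems: Part I}

Fix a background of order $N$ from Lemma \ref{back}. We treat both theorems at once. In Theorem \ref{A} we take $U=B_1$. In this section we define $p_0$ by changing the metric inside $B_1$.

\subsection{Scales}
For an integer $k\geq5$ put
\[
J_k=(N+2)(2k+9)(N+k+10),\qquad a_k=\frac1{J_{k+1}+1},\qquad L_k=\frac{4(k+2)}{a_k}.
\]
We write $x\lesssim y$ if $x\leq C_ky$, with $C_k$ depending only on $k$ and the background. Constants written $C$ do not depend on $k$. A triple $(k,\rho,\varepsilon)$ is \emph{admissible} if
\[
\rho\leq\rho(k)\qquad\text{and}\qquad \rho^{1/a_k}\leq\varepsilon\leq\rho^{J_k}.
\]
The threshold $\rho(k)>0$ is chosen so small that $\rho^{a_k}\leq\frac1{16}$, and that positive powers of $\rho$ absorb the finitely many constants $C_k$ occurring below. To an admissible triple we attach
\begin{equation}\label{scales}
\mu=\rho^k,\quad K=\lceil\rho^{-k-3}\rceil,\quad b=\rho^{2k+8},\quad d=\rho^{2k+9},\quad r^{N+2}=\varepsilon\rho^4 .
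\end{equation}
The choice of $J_k$ gives
\begin{equation}\label{rsmall}
r\leq d^{N+k+10}.
\end{equation}

Start with an admissible triple $(5,\rho_1,\varepsilon_1)$, and put $\rho_0=1$. Define
\[
\rho_{n+1}=\rho_n^{1+a_{k_n}},\qquad \varepsilon_{n+1}=\rho_n\varepsilon_n .
\]
Let $k_{n+1}=k_n+1$ if this gives an admissible triple, and $k_{n+1}=k_n$ otherwise. The exponent $\log\varepsilon_n/\log\rho_n$ evolves by $J\mapsto(J+1)/(1+a_k)$. While $k$ is constant, it increases to the fixed point $1/a_k>J_{k+1}$. So all the triples are admissible, and $k_n\to\infty$. We also have
\begin{equation}\label{ratio}
\rho_n/\rho_{n-1}\leq\rho_n^{a_{k_n}/2}.
\end{equation}

\subsection{The metric}
We describe level $n$ and drop the index $n$. Take the data of Proposition \ref{cloak} for $L=L_k$ and dilate them by $\rho$. This gives \emph{stations} $\rho y_1,\dots,\rho y_\ell$, a ball $\rho\Omega$, and an operator $W_\rho$ that scales like $D$. Insert the dilated modification \eqref{mix}, of strength $\mu$, in $\rho\Omega$.

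Near each station choose $K$ sites of each type $\alpha\in\mathcal A$ on the axis. We space them $3b$ apart, within distance $\lesssim Kb$ of the station. There are at most $d^{-1}$ sites in the level. At each of them insert the modification of Proposition \ref{site}, with size $r$. In both constructions take $s\geq3/a_k$, so that $\rho^s\leq\varepsilon^3$.

All the supports are disjoint and lie in the shell $\rho<|x|<2\rho$. Let $\cP_n$ be the sum of the modifications and let $w_n$ be the sum of the $w_y$. Then
\begin{equation}\label{en}
e_n:=(D+\cP_n)(z^N+w_n)=O_d(\varepsilon^3).
\end{equation}
The spinor $e_n$ is supported in the shell and vanishes on the balls $B(y,d)$. For a site $y$ we write $r_y$ and $d_y$ for the values at its level. The balls $B(y,d_y)$ are pairwise disjoint.

By \eqref{mix}, Proposition \ref{site} and \eqref{rsmall}, level $n$ changes the metric and the bundle map by at most $\rho_n$ in $C^{k_n-2}$. Since $k_n\to\infty$ and $\sum\rho_n\leq2\rho_1$, all levels together define a smooth metric and a smooth conformal bundle map $\mathcal U$. We let $p_0$ be the resulting parameter. It equals $p_*$ outside $B_{2\rho_1}$.

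\subsection{Linear estimates}
Let $p$ be as in the theorems. Outside $B_1$ we identify its Clifford bundle with that of $p_*$ as in \cite{BG}, including the density factor that preserves the $L^2$ product. Let $D_0$ be the operator that equals $D_p$ outside $B_1$ and $D$ on $B_1$. Put
\[
D_n=D_0+\cP_1+\dots+\cP_n .
\]
These operators are symmetric and $\F$-linear. Their limit is $D_\infty=\mathcal U^*D_p\,\mathcal U$.

Let $\iip{\cdot}{\cdot}$ be the $\F$-valued $L^2$ product, with real part $\ip{\cdot}{\cdot}$. Let $\xi$ be the product of $\psi_*$ and a bump function supported outside $B_1$, normalized by $\iip{\xi}{\psi_*}=1$. Since $\ker D_{p_*}=\psi_*\F$, the map
\begin{equation}\label{border}
L^2_1\times\F\to L^2\times\F,\qquad (u,\Lambda)\mapsto\big(D_nu-\xi\Lambda,\ \iip{\xi}{u}\big)
\end{equation}
is invertible when $\delta$ and $\rho_1$ are small. The bound on its inverse does not depend on $n$ or $p$.

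On $B_1$ the coefficients of $D_n$ are bounded in $C^2$, uniformly in $n$. The standard bound for the Green's function therefore applies. If $f$ is supported in $B_{1/2}$, $D_nu=f+\xi\Lambda$ and $\iip{\xi}{u}=0$, then
\begin{equation}\label{green}
|u(x)|\leq C\int\frac{|f(x')|}{|x-x'|^2}\,dx'\qquad\text{for }x\in B_{1/2}.
\end{equation}

\subsection{Configurations}
Let $\mathcal O$ be a set of sites of level at most $n$. Let $h=(h_y)_{y\in\mathcal O}$, where $h_y$ is in the domain of $F_y$, and put $\|h\|=\max\|h_y\|_\infty$. Let $(u[h],\Lambda[h])$ be the solution of
\begin{equation}\label{conf}
D_nu=\sum_{y\in\mathcal O}F_y(h_y)+\xi\Lambda,\qquad\iip{\xi}{u}=1 .
\end{equation}
Put
\[
\mathcal T(h)_y=\big(u[h]-G*F_y(h_y)\big)\big|_{B(y,8r_y)} .
\]
This is a harmonic spinor, because $D_n=D$ on $B(y,d_y)$.

\begin{definition}
A \emph{configuration of level $n$} is a set $\mathcal O$ as above together with a fixed point $h$ of $\mathcal T$. We write $u=u[h]$ and $\Lambda=\Lambda[h]$.
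\end{definition}

In a configuration we can replace $u$ on each ball $B(y,3r_y)$ by the branched spinor of Proposition \ref{switch}. The result $\psi$ solves $D_n\psi=\xi\Lambda$ away from its branch circles. Integration by parts shows that $\Lambda=\iip{\psi}{D_n\psi}$ is \emph{real}, also when $\F=\HH$.

\begin{lemma}\label{lip}
Put $\Delta=\sum_{y\in\mathcal O}r_y^2d_y^{-2}\|h_y-h_y'\|_\infty$. Then $\|\mathcal T(h)-\mathcal T(h')\|\leq C\Delta$. The difference $|u[h]-u[h']|$ is at most $C\Delta$ on $B_{1/2}\setminus\bigcup_{y\in\mathcal O} B(y,d_y)$, and at most $C\|h-h'\|$ on $B_{1/2}$. Moreover $C\Delta\leq\frac12\|h-h'\|$.
\end{lemma}

\begin{proof}
By \eqref{F1}, the source $f_y=F_y(h_y)-F_y(h'_y)$ has $L^1$ norm at most $Cr_y^2\|h_y-h_y'\|_\infty$. By \eqref{green}, its contribution to $u[h]-u[h']$ is at most $Cr_y^2d_y^{-2}\|h_y-h_y'\|_\infty$ outside $B(y,d_y)$. Inside that ball, its contribution minus $G*f_y$ is harmonic, and so obeys the same bound by the maximum principle. Also $|G*f_y|\leq C\|h_y-h_y'\|_\infty$. Finally, by \eqref{rsmall}, level $m$ contributes at most $\rho_m$ to $\sum r_y^2d_y^{-2}$.
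\end{proof}

\section{Proof of the main theorems: Part II}

\subsection{The inductive step}
Call a configuration of level $n-1$ \emph{good} if
\begin{equation}\label{good}
|u-z^N|\leq\varepsilon_n\ \text{ on }B_{4\rho_n},\qquad |\Lambda|\leq\rho_n^{-5}r_n^{2N+2}.
\end{equation}

\begin{pro}\label{step}
Let $(\mathcal O,h)$ be a good configuration of level $n-1$ with $\|h_y-P_y\|_\infty\leq\frac12c_1r_y^N$ for all $y\in\mathcal O$. There are at least two nonempty sets $\mathcal O'$ of sites of level $n$ for which $\mathcal O\cup\mathcal O'$ carries a good configuration $\hat h$ of level $n$ with
\begin{gather*}
\|\hat h_y-h_y\|_\infty\leq\varepsilon_{n+1}\ \text{ for }y\in\mathcal O,\qquad
\|\hat h_y-P_y\|_\infty\leq\tfrac14c_1r_n^N\ \text{ for }y\in\mathcal O',\\
|\hat u-u-w_n|\leq r_n\ \text{ on }B_{1/2}.
\end{gather*}
\end{pro}

\begin{proof}
We drop the index $n$ and write $a=a_k$, $L=L_k$ and $R=\rho_{n-1}/2$. The \emph{disturbance} $\mathfrak u=u-z^N$ is harmonic on $B_{2R}$, and $|\mathfrak u|\leq\varepsilon$ on $B_{4\rho}$. Let $\mathfrak u_L$ be its Taylor polynomial of degree $L$ at the origin.

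\textbf{Step 1: the choice of sites.} Apply Proposition \ref{cloak} to $\mathfrak u_L(\rho\,\cdot)$ and dilate by $\rho$. We obtain
\[
v=\sum_lG(\cdot-\rho y_l)\,m_l,\qquad v'=-G*(W_\rho v),\qquad |m_l|\lesssim\rho^2\varepsilon .
\]
We want station $l$ to emit the source $\mu^{-1}m_l$, and the first station to absorb $\Lambda$. Consider therefore the vectors
\[
\Big(\frac{m_l}{\mu\,r^{N+2}},\ \frac{\delta_{l1}\Lambda}{r^{2N+2}}\Big)\in\HH\oplus\R .
\]
By \eqref{scales} and \eqref{good} they have length $\lesssim\rho^{-k-2}$. By Proposition \ref{switch}\,\textbf{c}, each lies within a bounded distance of a combination $\sum_\alpha n_{l,\alpha}(m_\alpha,\sigma_\alpha)$ with integers $1\leq n_{l,\alpha}<K$.

Let $\mathcal O'$ consist of $n_{l,\alpha}$ sites of type $\alpha$ at station $l$, for all $l$ and $\alpha$. Adding one more site gives a second set, to which everything below applies as well. Put
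\[
E=G*\Big(\sum_{y\in\mathcal O'}F_y(P_y)-W_\rho v\Big).
\]

By \eqref{F3}, the integral of the sources at station $l$ differs from $\mu^{-1}m_l$ by $\lesssim r^{N+2}$. These sources have total mass $\lesssim Kr^{N+2}$ and lie within distance $\lesssim Kb$ of the station. Since $K^2b\leq\rho$ and $r^{N+2}\rho^{-2}=\rho^2\varepsilon$, we get
\begin{equation}\label{E1}
E=\mu^{-1}v+v'+O_\rho(\rho^2\varepsilon)\qquad\text{on }B_{\rho/2},\text{ on }\rho\Omega,\text{ and outside }B_{3\rho}.
\end{equation}
We have $4\rho_{n+1}=4\rho^{1+a}$ and $aL=4(k+2)$. So Proposition \ref{cloak}, Taylor's theorem for $\mathfrak u-\mathfrak u_L$, and \eqref{ratio} give
\begin{equation}\label{E2}
|\mathfrak u+E|\lesssim\rho^2\varepsilon\ \text{ on }B_{4\rho_{n+1}},\qquad |E|\lesssim\rho^2\varepsilon\ \text{ for }|x|\geq R/2 .
\end{equation}
There are at most $d^{-1}$ sites, so we also have the rough bounds
\begin{equation}\label{E3}
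\begin{aligned}
|E|+d\,|\nabla E|&\lesssim\varepsilon d^{-3}&&\text{outside }\textstyle\bigcup_{y\in\mathcal O'}B(y,d),\\
|E-G*F_y(P_y)|&\lesssim\varepsilon d^{-3}&&\text{on }B(y,d),\ y\in\mathcal O'.
\end{aligned}
\end{equation}

\textbf{Step 2: an approximate solution.} Let $\chi=O_R(1)$ equal $1$ on $B_{R/2}$ and be supported in $B_R$. Put $\tilde u=u+w_n+\chi E$. Write $\cP_n=\cP^{\mathrm{mix}}+\cP^{\mathrm{site}}$. Then $\iip{\xi}{\tilde u}=1$ and
\[
D_n\tilde u=\sum_{y\in\mathcal O}F_y(h_y)+\sum_{y\in\mathcal O'}F_y(P_y)+\xi\Lambda+f,
\]
where
\[
f=e_n+\cP^{\mathrm{site}}(\mathfrak u+E)+\big(\cP^{\mathrm{mix}}(\mathfrak u+E)-W_\rho v\big)+d\chi\cdot E .
\]

The first term is $\lesssim\varepsilon^3$ by \eqref{en}. The second is $\lesssim r\varepsilon d^{-N-4}\leq\rho^2\varepsilon$, by Proposition \ref{site}, \eqref{E3} and \eqref{rsmall}. On $\rho\Omega$ we have $\mathfrak u+E=\mu^{-1}v+O_\rho(\varepsilon)$ by \eqref{E1}. So by \eqref{mix} the third term is $\lesssim\mu\varepsilon/\rho$, and it is supported in $B_{2\rho}$. The last term is $\lesssim\rho^2\varepsilon/R$ by \eqref{E2}, and it is supported in $B_R$.

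Let $h^0$ equal $h_y$ on $\mathcal O$ and $P_y$ on $\mathcal O'$. From now on $u[\cdot]$ and $\mathcal T$ refer to level $n$ and to $\mathcal O\cup\mathcal O'$. By \eqref{green},
\begin{equation}\label{approx}
|u[h^0]-\tilde u|\lesssim\rho^2\varepsilon\quad\text{on }B_{1/2}.
\end{equation}

\textbf{Step 3: the exact solution.} Put $h^1=\mathcal T(h^0)$. Near the old sites $\tilde u=u$. Near a new site $\tilde u=P_y+\mathfrak u+E$. So \eqref{approx} and \eqref{E3} give
\begin{equation}\label{hh}
\|h^1_y-h^0_y\|_\infty\lesssim\rho^2\varepsilon\ \text{ for }y\in\mathcal O,\qquad
\|h^1_y-h^0_y\|_\infty\lesssim\varepsilon d^{-3}\ \text{ for }y\in\mathcal O' .
\end{equation}
By \eqref{rsmall} we have $r^N=\varepsilon\rho^4r^{-2}\geq\varepsilon d^{-4}$. Also $\varepsilon\leq\rho_{n-1}r_y^N$ for every old site. So $h^1$ lies well inside the domain of $\mathcal T$. By Lemma \ref{lip},
\[
\|\mathcal T(h^1)-h^1\|\lesssim\rho^2\varepsilon+d^{-1}\cdot r^2d^{-2}\cdot\varepsilon d^{-3}\lesssim\rho^2\varepsilon .
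\]
The contraction principle gives a fixed point $\hat h$ with $\|\hat h-h^1\|\lesssim\rho^2\varepsilon$. Thus \eqref{hh} holds for $\hat h$ in place of $h^1$, which proves the first two estimates of the proposition.

Lemma \ref{lip} and \eqref{approx} now give
\begin{equation}\label{final}
|\hat u-\tilde u|\lesssim\rho^2\varepsilon\ \text{ on }B_{1/2}\setminus\bigcup_{y\in\mathcal O\cup\mathcal O'}B(y,d_y),\qquad |\hat u-\tilde u|\lesssim\varepsilon d^{-3}\ \text{ on }B_{1/2}.
\end{equation}
Together with \eqref{E2}, this yields $|\hat u-z^N|\leq\rho\varepsilon=\varepsilon_{n+1}$ on $B_{4\rho_{n+1}}$. By \eqref{E3} and \eqref{F1} we have $|E|\lesssim r^N$. Hence $|\hat u-u-w_n|\lesssim r^N$, and so it is at most $r$.

\textbf{Step 4: the obstruction.} Put $u^\flat=u+w_n$. Then
\[
D_nu^\flat=\sum_{y\in\mathcal O}F_y(h_y)+\xi\Lambda+e_n+\cP_n\mathfrak u .
\]
We expand the identity $\ip{D_n\hat u}{u^\flat}=\ip{\hat u}{D_nu^\flat}$. Near an old site, $u^\flat=h_y+G*F_y(h_y)$ and $\hat u=\hat h_y+G*F_y(\hat h_y)$. The terms containing $G$ cancel by symmetry, and we get
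\begin{align*}
\hat\Lambda-\Lambda={}&-\sum_{y\in\mathcal O'}\ip{F_y(\hat h_y)}{u^\flat}
-\sum_{y\in\mathcal O}\big(\ip{F_y(\hat h_y)}{h_y}-\ip{F_y(h_y)}{\hat h_y}\big)\\
&+\ip{\hat u}{e_n}+\ip{\hat u}{\cP_n\mathfrak u}.
\end{align*}
The sum over $\mathcal O$ is $\lesssim\varepsilon^2$ by \eqref{F2}. The term $\ip{\hat u}{e_n}$ is $\lesssim\varepsilon^3$.

On the support of $\cP_n$ we have $|\cP_n\mathfrak u|\lesssim\varepsilon$, and $|\hat u-z^N-w_n|\lesssim\varepsilon d^{-3}$ by \eqref{E3} and \eqref{final}. Since $w_n$ has compact support and $\mathfrak u$ is harmonic there,
\[
\ip{z^N+w_n}{\cP_n\mathfrak u}=\ip{e_n-Dw_n}{\mathfrak u}=\ip{e_n}{\mathfrak u}.
\]
So the last term is $\lesssim\varepsilon^2d^{-3}$.

Near a new site $u^\flat=P_y+\mathfrak u$. By \eqref{F1}, \eqref{F3} and \eqref{hh}, the number $\ip{F_y(\hat h_y)}{u^\flat}$ differs from $r^{2N+2}\sigma_{\alpha(y)}$ by $\lesssim r^{N+2}\varepsilon d^{-3}\leq\varepsilon^2d^{-3}$. Altogether,
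\[
\Big|\hat\Lambda-\Lambda+r^{2N+2}\sum_{y\in\mathcal O'}\sigma_{\alpha(y)}\Big|\lesssim\varepsilon^2d^{-4}\leq\varepsilon^2\rho^8r^{-2}=r^{2N+2}.
\]
The choice made in Step 1 now gives $|\hat\Lambda|\lesssim r^{2N+2}$, and hence $|\hat\Lambda|\leq\rho^{-1}r^{2N+2}$.

Finally, $(r_n/r_{n+1})^{N+2}=\rho^{-1-4a}\leq\rho^{-2}$. So $(r_n/r_{n+1})^{2N+2}\leq\rho^{-4}$, and $|\hat\Lambda|\leq\rho_{n+1}^{-5}r_{n+1}^{2N+2}$. The new configuration is good.
\end{proof}

\subsection{The limit}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
The configuration of level $0$ has $\mathcal O=\emptyset$. By \eqref{border} it satisfies $\|u-\psi_*\|_{L^2_1}+|\Lambda|\leq C\delta$. By interior estimates it is good once $\delta$ is small. This fixes $\delta$.

For a site $y$ of level $m$ we have $\sum_{n>m}\varepsilon_{n+1}\leq\frac14c_1r_m^N$. So Proposition \ref{step} can be applied at every level. We obtain configurations with spinors $u_n$ and obstructions $\Lambda_n\to0$. For each site $y$ that is turned on, the incoming fields converge uniformly to some $h_y$ in the domain of $F_y$.

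The $u_n$ converge uniformly on $B_{1/2}$. They also converge in $L^2_1$ outside $B_{1/2}$. To see this, multiply $u_n-u_{n-1}$ by a cut-off function that vanishes on $B_{1/4}$ and equals $1$ outside $B_{1/2}$, and apply the inverse of \eqref{border}. The limit $u$ satisfies $\iip{\xi}{u}=1$ and $u(0)=0$, and
\[
D_\infty u=\sum_yF_y(h_y)\ \text{ on }M\setminus\{0\},\qquad u=h_y+G*F_y(h_y)\ \text{ on }B(y,8r_y).
\]
On each $B(y,3r_y)$ replace $u$ by the branched spinor of Proposition \ref{switch}. We get a nonzero two-valued solution $\psi$ of $D_\infty\psi=0$. Its branch set consists of the origin and one circle for each site that is on. It is nondegenerate along each circle.

It remains to check the regularity at the origin. On $B_{4\rho_n}\setminus B_{2\rho_{n+1}}$, the estimates \eqref{good} and Proposition \ref{step} give $|u-z^N-w_n|\leq3r_n$. Outside the balls $B(y,3r_n)$ this difference is mapped to $-e_n$ by $D_\infty$. Interior estimates on balls of radius $r_n$ show that $\nabla u$ is bounded, uniformly in $n$, outside the balls $B(y,4r_y)$.

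On $B(y,5r_y)$, Proposition \ref{switch}\,\textbf{a} bounds the $C^{0,1/2}$ seminorm of $|\psi|$ by $Cr_y^{N-1/2}$, and $\|\nabla\psi\|^2_{L^2}$ by $Cr_y^{2N+1}$. The latter bounds are summable. Hence $|\psi|\in C^{0,1/2}(M)$ and $\nabla\psi\in L^2$. So $\mathcal U\psi$ is a $\Zt$-harmonic spinor of chain type for $p$.

There were at least two choices at each level, and different sequences of choices give different branch sets. This gives continuum many spinors.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{inv}}
Let $\mathsf L=H'\circ\curl$. It suffices to express $f$ as a differential operator applied to $\mathsf L^*f$, since the adjoint of that operator is then a right inverse of $\mathsf L$. We use the coordinates of \eqref{coord}, and $\nabla$, $\nabla^2$, $\Delta$ refer to $(\zeta_1,\zeta_2)$. By \eqref{Hprime}, $\mathsf L^*f$ consists of the curls of
\[
(0,\ \beta^2\partial_tf,\ -\partial_2f),\qquad(-\beta^2\partial_tf,\ 0,\ \partial_1f),\qquad \beta^{-1}\big(\partial_2(\beta^2f),\ -\partial_1(\beta^2f),\ 0\big).
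\]
Up to sign, its components include
\begin{gather*}
\partial_1\partial_2f,\qquad \partial_1^2f+\beta^2\partial_t^2f,\qquad \partial_2^2f+\beta^2\partial_t^2f,\qquad \nabla(\beta^2\partial_tf),\\
\beta\Delta f+3\nabla\beta\cdot\nabla f+2f\Delta\beta .
\end{gather*}
Write $\equiv$ for equality modulo differential operators applied to $\mathsf L^*f$, and $\nabla^2_0$ for the trace-free Hessian. Note that $\beta$ is a constant multiple of $|\zeta|^{-\nu}$, with $\nu=2N/(2N+1)\in(0,1)$.

We have $\nabla_0^2f\equiv0$. Differentiating in $t$ and using $\nabla(\beta^2\partial_tf)\equiv0$, we get
\[
\beta^2\,\partial_tf\;\nabla_0^2(\beta^{-2})\equiv0 .
\]
Since $\nabla_0^2(\beta^{-2})$ has no zeros, $\partial_tf\equiv0$. Hence $\nabla^2f\equiv0$. The last component now gives $2\nu f-3\,\zeta\cdot\nabla f\equiv0$. Taking the gradient yields $(2\nu-3)\nabla f\equiv0$, and then $f\equiv0$. All coefficients used are smooth functions of $z\neq0$. \qed

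\subsection{The model circle}

\begin{lemma}\label{model}
There is a $\Zt$-harmonic spinor on Euclidean $\R^3$ that is nondegenerate along a circle in $B_1$, has no zeros outside $B_1$, and has outgoing part $Gm_0+O(|x|^{-3})$ with $m_0\neq0$.
\end{lemma}

\begin{proof}
Use oblate spheroidal coordinates $\lambda\in\R$ and $\nu\in[-1,1]$, defined by $|z|^2=(1+\lambda^2)(1-\nu^2)$ and $t=\lambda\nu$. They describe the double cover of $\R^3$ branched along the unit circle in the plane $t=0$, with involution $(\lambda,\nu)\mapsto(-\lambda,-\nu)$. On axially symmetric functions the Laplacian is a multiple of $\partial_\lambda(1+\lambda^2)\partial_\lambda+\partial_\nu(1-\nu^2)\partial_\nu$. So the function
\[
\phi=\tfrac12(3\nu^2-1)\big((3\lambda^2+1)\arctan\lambda+3\lambda\big)+2\arctan\lambda
\]
is harmonic, and it is odd under the involution.

Near the circle, $\phi=-2\operatorname{Re}(\lambda+\qi\nu)^3$ up to terms of fifth order in $(\lambda,\nu)$. Moreover $(\lambda+\qi\nu)^2=|x|^2-1+2\qi t$ is a complex coordinate normal to the circle. Hence $D\phi$ is a nondegenerate $\Zt$-harmonic spinor. On the sheet $\lambda>0$,
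\[
\phi=\tfrac{\pi}{4}\big(9t^2-3|x|^2\big)+\tfrac{3\pi}2-\frac{2}{|x|}+O(|x|^{-3})\qquad\text{as }|x|\to\infty .
\]
The quadratic form is nondegenerate, so $D\phi$ has no zeros far out. The term $-2/|x|$ gives $m_0\neq0$. A dilation completes the proof.
\end{proof}

\end{document}
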